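\documentclass{amsart}
\usepackage{amssymb}
\usepackage[headings]{fullpage}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\roman{enumi}}

\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{notation}[equation]{Notation}
\newtheorem{construction}[equation]{Construction}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\OO}{\mathcal O}
\newcommand{\NN}{\mathcal N}
\newcommand{\minus}{\smallsetminus}
\DeclareMathOperator{\Hilb}{Hilb}

\title{Hilbert Polynomials and Hilbert Schemes of Products of Projective Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For a product $X$ of projective spaces, we ask what remains of Macaulay's
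classification of Hilbert polynomials and of Hartshorne's connectedness
theorem. Both fail in a strong sense once $X$ has enough factors. The
connected components of Hilbert schemes of $X$ count the solutions of a
prescribed Diophantine equation, and recognizing Hilbert polynomials on a
fixed $X$ is NP-hard. Every finitely presented group is the fundamental
group of a Hilbert scheme of one fixed complex $X$. We also show that all
the Hilbert schemes of $X$ are connected if and only if $X$ is a projective
space, $(\PP^1)^2$ or $(\PP^1)^3$.
\end{abstract}

\maketitle

\section{Introduction}

Let $X=\PP^{r_1}\times\cdots\times\PP^{r_n}$, with all $r_i\ge1$, over an
algebraically closed field $\Bbbk$. A closed subscheme $Z$ of $X$ has a
\emph{Hilbert polynomial} $P_Z(t_1,\dots,t_n)=\chi(\OO_Z(t_1,\dots,t_n))$,
and the subschemes with a given polynomial $P$ are parametrized by a
projective scheme $\Hilb^P(X)$. When $n=1$, a theorem of F.~Macaulay says
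which polynomials occur. They are those of lex-segment ideals, and among
the integer-valued polynomials they are cut out by finitely many polynomial
inequalities on the coefficients (see \cite[Corollary~5.7]{Har66}).
R.~Hartshorne \cite{Har66} proved that each non-empty $\Hilb^P(\PP^r)$ is
connected.

Much work has gone into extending these two theorems. G.~Clements and
B.~Lindstr\"om \cite{CL69} extended the first to quotients by powers of the
variables, and S.~Murai and I.~Peeva \cite{MP12} proved connectedness for
those rings. V.~Gasharov, Murai and Peeva \cite{GMP11} treated Veronese
rings. G.~Caviglia and M.~Kummini \cite{CK13} proposed to classify Hilbert
functions through \emph{poset embeddings}, that is, order-preserving choices
of one ideal for each Hilbert function. In the multigraded setting,
A.~Aramova, K.~Crona and E.~De~Negri \cite{ACD00} studied bigraded Hilbert
functions, and D.~Maclagan and G.~Smith \cite{MS05} extended Gotzmann's
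regularity theorem. F.~Santos \cite{San05} found disconnected multigraded
Hilbert schemes, in the sense of \cite{HS04}, for non-standard gradings.
The closest earlier result is due to Y.~Cid-Ruiz \cite{CR26}, who exhibited
an infinite family of disconnected Hilbert schemes of $\PP^2\times\PP^1$.

This leaves two problems:
\begin{enumerate}
\item Can the Hilbert polynomials of subschemes of $X$ be classified?
\item For which $X$ is every $\Hilb^P(X)$ connected, and how complicated can
its topology be for the other $X$?
\end{enumerate}
We start from a finite version of the embedding problem of \cite{CK13}.
Prescribe finitely many Hilbert polynomials and some containments, and
consider the space of all systems of subschemes that realize them. In a
projective space, lex-segment ideals solve every such problem that is
numerically possible. In a product, we show that these spaces can encode
arithmetic (Theorem~\ref{thm:systems}), and that each of them, up to a
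simply connected factor, is an ordinary Hilbert scheme of a larger product
(Theorem~\ref{thm:diagrams}).

The answer to the first problem is negative. Given a Diophantine equation
with parameters, every $X$ with enough factors has a polynomial family of
Hilbert schemes whose connected components are in bijection with the
solutions in $\{1,\dots,N\}^m$ (Theorem~\ref{thm:diophantine}). Here $X$
depends neither on the parameters nor on $N$. It follows that, for a fixed
$X$ with enough factors, the set of Hilbert polynomials cannot be described
by polynomial inequalities and congruences, membership in it is NP-hard, and
it is undecidable whether a one-parameter family meets it
(Corollary~\ref{cor:nomacaulay}).

As for the second problem, Theorem~\ref{thm:classification} shows that
Hartshorne's theorem holds for $\PP^r$, $(\PP^1)^2$ and $(\PP^1)^3$, and for
no other product. Theorem~\ref{thm:groups} shows that, for a fixed complex
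$X$ with enough factors, every finitely presented group is the fundamental
group of some $\Hilb^P(X)$. This is a global counterpart of R.~Vakil's
Murphy's law \cite{Vak06}, which concerns singularities. The idea of
encoding arithmetic by incidences goes back to von Staudt and Mn\"ev; in our
case the unknowns are lengths of finite schemes, rather than elements of
$\Bbbk$. Section~\ref{sec:unipotent} contains two topological facts that are
needed for the statements about fundamental groups.

\subsection*{Notation and terminology}
A \emph{product} is a product of projective spaces of positive dimension.
For $S\subseteq\{1,\dots,n\}$, we write $X_S$ for the product of the factors
of $X$ indexed by $S$. Subschemes are closed, and parameter spaces are given
their reduced structure. We write $Z\sim Z'$ if $Z$ and $Z'$ lie in the same
connected component of a Hilbert scheme. The \emph{colength} of
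$Z\subseteq Z'$ is the length of $\mathcal I_Z/\mathcal I_{Z'}$.

The characteristic of $\Bbbk$ is arbitrary, except that statements about
fundamental groups refer to $\Bbbk=\CC$ and the classical topology. A
continuous map is a \emph{$1$-equivalence} if it is bijective on connected
components and induces isomorphisms of fundamental groups at all base
points. If two of $f$, $g$ and $f\circ g$ are $1$-equivalences, so is the
third.

\section{Generalities}
\label{sec:generalities}

We will use the following facts without comment. We have
$P_{Z\cup Z'}=P_Z+P_{Z'}-P_{Z\cap Z'}$. If $Z\subseteq Z'$, then
$P_Z\le P_{Z'}$ when all the arguments are large, and $P_Z=P_{Z'}$ only if
$Z=Z'$. If $W$ and $Y$ are products and $Z\subseteq W\times Y$, then the
Hilbert polynomial of the generic fibre of $Z$ over $Y$ is the coefficient,
in $P_Z$, of the top-degree term of $P_Y$.

\begin{lemma}
\label{lemma:cylinder}
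Let $W$ and $Y$ be products over any field. If $Z\subseteq W\times Y$ has
Hilbert polynomial $p(s)P_Y(t)$, then $Z=A\times Y$ for a subscheme $A$ of
$W$ with $P_A=p$. In particular, $\Hilb^{p}(W)$ is homeomorphic to
$\Hilb^{pP_Y}(W\times Y)$.
\end{lemma}

\begin{proof}
Fix $s$ with all entries large, and let $\mathcal E$ be the direct image of
$\OO_Z(s,0)$ on $Y$. It is a quotient of $H^0(\OO_W(s))\otimes\OO_Y$, and its
Hilbert polynomial is $p(s)P_Y$, so its rank is $p(s)$. Choose $p(s)$ global
sections that form a basis at the generic point. They define an injection
$\OO_Y^{p(s)}\to\mathcal E$, which is an isomorphism because the Hilbert
polynomials agree. Hence the kernel of
$H^0(\OO_W(s))\otimes\OO_Y\to\mathcal E$ is $V\otimes\OO_Y$ for a subspace $V$
of $H^0(\OO_W(s))$. This kernel is the direct image of $\mathcal I_Z(s,0)$,
and it generates $\mathcal I_Z(s,0)$ since $s$ is large. So $Z$ is defined by
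the forms in $V$.
\end{proof}

\begin{lemma}
\label{lemma:points}
Let $Z\sim Z'$ be proper subschemes of $X$. If $Z\subseteq W$ and
$Z'\subseteq W'$ have the same finite colength, then $W\sim W'$.
\end{lemma}

\begin{proof}
By induction we may assume that the colength is one. Let $H$ be the connected
component that contains $Z$. The pairs $Z''\subset W''$ of colength one with
$Z''\in H$ form a projective variety over $H$. Its fibre over $Z''$ is
parametrized by $\PP(\mathcal I_{Z''})$, which maps onto $X$ with projective
spaces as fibres and is therefore connected. So the variety of pairs is
connected.
\end{proof}

\begin{lemma}
\label{lemma:artin}
Let $(A,\mathfrak m)$ be a finite local $\Bbbk$-algebra, and let
$0\le b\le\dim_\Bbbk A$. The variety of ideals $J$ with $\dim_\Bbbk A/J=b$ is
non-empty and connected. If $\Bbbk=\CC$, it is simply connected.
\end{lemma}

\begin{proof}
It is the image of the variety of chains
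$A=J_0\supset J_1\supset\cdots\supset J_b$ of ideals with one-dimensional
quotients. Given $J_i\ne0$, the choices of $J_{i+1}$ form the non-empty
projective space $\PP(J_i/\mathfrak mJ_i)$. This proves the first assertion.
Our variety is also the fixed locus of the unipotent group $1+\mathfrak m$
on a Grassmannian of subspaces of $A$, so Lemma~\ref{lemma:unipotent} gives
the second.
\end{proof}

\section{Diagrams of subschemes}
\label{sec:diagrams}

We show that containments between subschemes of a product $Y$ can be imposed
by a single Hilbert polynomial on a larger product.

\begin{defn}
A \emph{diagram} $Q$ on $Y$ is a finite directed graph together with a
non-zero polynomial $P_\alpha$ for each vertex $\alpha$. We assume that there
are at least three vertices, no loops, and at most one arrow between any two
vertices. Set
\[
\Hilb^Q(Y)=\Big\{(C_\alpha)\in\prod_\alpha\Hilb^{P_\alpha}(Y):
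C_\alpha\subseteq C_\beta\text{ for every arrow }\alpha\to\beta\Big\}.
\]
\end{defn}

\begin{thm}
\label{thm:diagrams}
Let $Q$ be a diagram on $Y$ with $v$ vertices and $e$ arrows, and let $X$ be
a product with $n\ge e+4v+4$ factors. Then there is a polynomial $P$ such
that $\Hilb^P(Y\times X)$ is homeomorphic to $X\times\Hilb^Q(Y)$. For a fixed
graph, $P$ is an affine-linear function of the $P_\alpha$.
\end{thm}

When $\Bbbk=\CC$, the homeomorphism holds in the classical topology too.

\begin{construction}
\label{constr:P}
Add two vertices $\infty_1$ and $\infty_2$, both with polynomial $P_Y$, and an
arrow from each old vertex to each of them. This does not change
$\Hilb^Q(Y)$, since $C_{\infty_j}=Y$. Allot the indices $1,\dots,n$ so that
each arrow gets one, which we identify with the arrow, and each vertex gets
at least two, which we call its \emph{private} indices. Let $T_\alpha$ consist
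of the private indices of $\alpha$ and the arrows that begin or end at
$\alpha$. For $\alpha\ne\beta$, the set $T_\alpha\cap T_\beta$ consists of the
arrow between them, if there is one, and is empty otherwise.

For $S\subseteq\{1,\dots,n\}$, define
\[
P_S=\begin{cases}
P_Y&\text{if }S=\varnothing,\\
P_\beta&\text{if $S$ consists of one arrow }\alpha\to\beta,\\
P_\alpha&\text{if $S$ is any other subset of }T_\alpha,\\
0&\text{if $S$ is contained in no }T_\alpha.
\end{cases}
\]
Write $h_i=\binom{t_i+r_i}{r_i}$ and $h_S=\prod_{i\in S}h_i$, and set
\[
P(s,t)=\sum_SP_S(s)\prod_{i\in S}(h_i-1).
\]
For $o\in X$ and $C=(C_\alpha)\in\Hilb^Q(Y)$, let
\[
L_\alpha(o)=\{x\in X:x_i=o_i\text{ for all }i\notin T_\alpha\}
\qquad\text{and}\qquad
Z(o,C)=\bigcup_\alpha C_\alpha\times L_\alpha(o).
\]
\end{construction}

\begin{lemma}
\label{lemma:polynomial}
The Hilbert polynomial of $Z(o,C)$ is $P$.
\end{lemma}

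\begin{proof}
Choose coordinates in which each $o_i$ is a coordinate point. The
\emph{support} of a monomial in the coordinates of $X$ is the set of $i$ such
that it involves a coordinate of the $i$th factor vanishing at $o_i$. There
are $\prod_{i\in S}(h_i-1)$ monomials of degree $t$ with support $S$. The
intersection of the ideals of the $C_\alpha\times L_\alpha(o)$ is graded by
these monomials. The coefficient of a monomial with support $S$ is the ideal
of the union of those $C_\alpha$ for which $S\subseteq T_\alpha$. This union
has Hilbert polynomial $P_S$.
\end{proof}

\begin{lemma}
\label{lemma:pieces}
Let $Z\in\Hilb^P(Y\times X)$. For each vertex $\alpha$ there is a subscheme
$A_\alpha$ of $Y\times X_{T_\alpha^c}$, with Hilbert polynomial $P_\alpha(s)$,
such that $A_\alpha\times X_{T_\alpha}\subseteq Z$.
\end{lemma}

\begin{proof}
Let $i$ be a private index of $\alpha$. If $i\in S$, then $P_S=P_\alpha$ when
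$S\subseteq T_\alpha$, and $P_S=0$ otherwise. So the generic fibre of $Z$ over
$X_{\{i\}}$ has Hilbert polynomial $P_\alpha h_{T_\alpha\minus i}$. By
Lemma~\ref{lemma:cylinder}, it is the product of $X_{T_\alpha\minus i}$ and a
subscheme defined over $\Bbbk(X_{\{i\}})$. Hence the generic fibre of $Z$ over
$X_{T_\alpha}$ has polynomial $P_\alpha$ and is defined over the subfield
$\Bbbk(X_{\{i\}})$ of $\Bbbk(X_{T_\alpha})$. The same holds for a second
private index $i'$. Since $\Bbbk(X_{\{i\}})\cap\Bbbk(X_{\{i'\}})=\Bbbk$, this
fibre comes from a subscheme $A_\alpha$ defined over $\Bbbk$. Its closure
$A_\alpha\times X_{T_\alpha}$ lies in $Z$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:diagrams}]
Let $Z\in\Hilb^P(Y\times X)$, and take the $A_\alpha$ from
Lemma~\ref{lemma:pieces}. Let $c$ be an arrow $\alpha\to\beta$. By the
definition of $P$, the generic fibre of $Z$ over $X_{\{c\}}$ has Hilbert
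polynomial
\[
P_\alpha h_{T_\alpha\minus c}+P_\beta h_{T_\beta\minus c}-P_\alpha .
\]
This fibre contains $A_\alpha\times X_{T_\alpha\minus c}$ and
$A_\beta\times X_{T_\beta\minus c}$, with scalars extended. Therefore the
intersection $W_c$ of these two schemes satisfies
\begin{equation}
\label{eq:overlap}
P_{W_c}\ge P_\alpha\quad\text{when all the arguments are large.}
\end{equation}

Consider first $\beta=\infty_j$. By Lemma~\ref{lemma:cylinder},
$A_\beta=Y\times\{o^j\}$ for a point $o^j$ of $X_{T_\beta^c}$. As
$T_\alpha\minus c$ is disjoint from $T_\beta$, the scheme $W_c$ is the product
of a point and
\[
A_\alpha\cap\{x_i=o^j_i\text{ for all }i\notin T_\alpha\cup T_\beta\}.
\]
By \eqref{eq:overlap}, this intersection is all of $A_\alpha$.

Each index $i$ lies outside $T_{\infty_j}$ for some $j$; set $o_i=o_i^j$. If
both values of $j$ are possible, they give the same $o_i$. Indeed, $i$ lies
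outside $T_\alpha$ for some old vertex $\alpha$, and both $x_i=o_i^1$ and
$x_i=o_i^2$ hold on the non-empty scheme $A_\alpha$. We have thus found
$o\in X$ and $C_\alpha\subseteq Y$ such that
$A_\alpha\times X_{T_\alpha}=C_\alpha\times L_\alpha(o)$ for all $\alpha$.

Now, for any arrow $c$ from $\alpha$ to $\beta$, the scheme $W_c$ is the
product of a point and $C_\alpha\cap C_\beta$. So \eqref{eq:overlap} gives
$C_\alpha\subseteq C_\beta$, and $C\in\Hilb^Q(Y)$. Since $Z(o,C)\subseteq Z$,
Lemma~\ref{lemma:polynomial} shows that $Z=Z(o,C)$.

The pair $(o,C)$ can be recovered from the generic fibres of $Z(o,C)$ over the
$X_{T_\alpha}$. Hence the projective variety of triples $(o,C,Z)$, with
$Z\in\Hilb^P(Y\times X)$ containing every $C_\alpha\times L_\alpha(o)$, projects
bijectively to both $X\times\Hilb^Q(Y)$ and $\Hilb^P(Y\times X)$. These
projections are proper, so they are homeomorphisms.
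\end{proof}

\section{Arithmetic in Hilbert schemes}
\label{sec:arithmetic}

We now build diagrams out of systems of inequalities, and apply this to
Diophantine equations and to fundamental groups.

\begin{defn}
\label{defn:system}
A \emph{monotone system} consists of variables $x_1,\dots,x_m$, a positive
integer $N_v$ for each variable, called its \emph{range}, and finitely many
inequalities
\[
u_1+\cdots+u_r\ge b,
\]
where $b\ge r\ge1$ are integers. Each \emph{term} $u_j$ is a non-empty product
of \emph{literals}, that is, of the symbols $x_v$ and $\bar x_v$. No variable
may be involved more than once in the same inequality. The \emph{shape} of the
system is what remains when the ranges and the bounds $b$ are forgotten.

At a real point $\xi\in\prod_v[1,N_v]$, give $x_v$ the value
$\lfloor\xi_v\rfloor$ and $\bar x_v$ the value $\lfloor N_v+1-\xi_v\rfloor$.
The \emph{solution complex} $K$ is the set of $\xi$ at which all the
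inequalities hold.
\end{defn}

The values of $x_v$ and $\bar x_v$ add up to $N_v+1$ if $\xi_v$ is an integer,
and to $N_v$ otherwise. Subdivide $\prod_v[1,N_v]$ into unit cubes. The values
of the literals are constant on each open cell and do not decrease on passing
to a face, so $K$ is a subcomplex.

\begin{thm}
\label{thm:systems}
For each shape there is an integer $n_0$ with the following property. Let $X$
be a product with at least $n_0$ factors. For every monotone system of that
shape there is a polynomial $P$, depending affine-linearly on the ranges and
the bounds, such that the connected components of $\Hilb^P(X)$ are in
bijection with those of $K$. If $\Bbbk=\CC$, corresponding components have
isomorphic fundamental groups.
\end{thm}

\begin{construction}
\label{constr:Q}
Let $Y$ be the product of the first $2m$ factors of $X$, indexed by the
literals. We list the vertices of a diagram $Q$ on $Y$, and describe the
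subschemes that they can take. The descriptions follow from
Lemma~\ref{lemma:cylinder}.
\begin{enumerate}
\item For each literal $i$, there is a vertex with polynomial
$(s_i+1)\prod_{j\ne i}\binom{s_j+r_j}{r_j}$. It is the preimage of a line
$\Lambda_i$ in the $i$th factor.
\item One vertex has polynomial $\prod_i(s_i+1)$ and arrows to all the
vertices in (i). It is $\Lambda=\prod_i\Lambda_i$. Every vertex below has an
arrow to this one.
\item One vertex has polynomial $1$. It is a point $o\in\Lambda$.
\item For each non-empty proper set $S$ of literals, there is a vertex with
polynomial $\prod_{i\in S}(s_i+1)$ and an arrow from $o$. It is
$\Lambda_S=\{y\in\Lambda:y_i=o_i\text{ for all }i\notin S\}$. For each union of
such subschemes that is used below, there is a vertex that has the Hilbert
polynomial of the union and receives arrows from its members. It is that
union.
\item For each variable $x_v$, there is a vertex with polynomial
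$N_v\prod_{i\ne x_v,\bar x_v}(s_i+1)$, an arrow from $o$, and an arrow to
$\{y_{x_v}=o_{x_v}\}\cup\{y_{\bar x_v}=o_{\bar x_v}\}$. It is the preimage in
$\Lambda$ of a subscheme $A_v$ of $\Lambda_{x_v}\times\Lambda_{\bar x_v}$ of
length $N_v$. The scheme $A_v$ contains the \emph{origin}
$(o_{x_v},o_{\bar x_v})$ and lies in the union of the two axes through it.
\item For each inequality $c$, say $u_1+\cdots+u_r\ge b$, let $S_j$ be the set
of literals in $u_j$. There is a vertex with polynomial $b-r+1$, and with
arrows to $\bigcup_j\Lambda_{S_j}$ and to all the vertices in (v). It is a
subscheme $B_c$, of length $b-r+1$, of
\[
M_c=\Big(\prod_vA_v\Big)\cap\bigcup_j\Lambda_{S_j}.
\]
\end{enumerate}
Write $\NN=\Hilb^Q(Y)$. A point of $\NN$ amounts to a choice of the flags
$o_i\in\Lambda_i$, the $A_v$ and the $B_c$. The graph of $Q$ depends only on
the shape of the system.
\end{construction}

\begin{notation}
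Given the flags and the $A_v$, and a literal $i\in\{x_v,\bar x_v\}$, let
$\ell(i)$ be the length of the intersection of $A_v$ with the axis in the
direction of $\Lambda_i$. This number is positive, and upper semicontinuous
on $\NN$. The two axes meet in a reduced point, so
$\ell(x_v)+\ell(\bar x_v)\le N_v+1$.
\end{notation}

\begin{lemma}
\label{lemma:length}
Given the flags and the $A_v$, the scheme $M_c$ has length at least $b-r+1$ if
and only if the inequality $c$ holds when each literal $i$ has the value
$\ell(i)$.
\end{lemma}

\begin{proof}
The sets $S_j$ are disjoint, and their union $S$ contains at most one literal
of each variable. Hence $(\prod_vA_v)\cap\Lambda_S$ is a product
$\prod_{i\in S}D_i$, where $D_i\subseteq\Lambda_i$ has length $\ell(i)$ and
contains $o_i$. Let $E_j=\prod_{i\in S_j}D_i$, and let $\mathfrak m_j$ be the
ideal of the origin in the coordinate ring of $E_j$. Then $M_c$ is defined in
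$\prod_jE_j$ by the ideal $\sum_{j\ne j'}\mathfrak m_j\mathfrak m_{j'}$. Its
coordinate ring is $\Bbbk\oplus\bigoplus_j\mathfrak m_j$, which has dimension
$1-r+\sum_j\prod_{i\in S_j}\ell(i)$.
\end{proof}

The next lemma is well known; see \cite{Ran05}.

\begin{lemma}
\label{lemma:chain}
Fix the flags. The variety $\Gamma_v$ of those $A_v$ that are supported at the
origin is a chain of $N_v-1$ projective lines (a point, if $N_v=1$). Number
its ends and nodes $1,\dots,N_v$, and index the rest of the line from $p$ to
$p+1$ by the interval $(p,p+1)$. On the piece indexed by a cell $\sigma$ of
$[1,N_v]$, the numbers $\ell(x_v)$ and $\ell(\bar x_v)$ are the values of $x_v$
and $\bar x_v$ on $\sigma$.
\end{lemma}

\begin{proof}
Let $J$ be the ideal of $A_v$ in $\Bbbk[[y,z]]/(yz)$, and let $p=\ell(x_v)$ and
$q=\ell(\bar x_v)$. The images of $J$ on the two branches are $(y^p)$ and
$(z^q)$, so $(y^{p+1},z^{q+1})\subseteq J\subseteq(y^p,z^q)$. Either
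$J=(y^p,z^q)$ and $p+q=N_v+1$, or $J=(y^p+az^q)$ with $a\ne0$ and $p+q=N_v$. In
the second case, the limits as $a\to0$ and as $a\to\infty$ are
$(y^p,z^{q+1})$ and $(y^{p+1},z^q)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:systems}]
Products are connected and, over $\CC$, simply connected. By
Theorem~\ref{thm:diagrams}, it is therefore enough to compare $\NN$ with $K$.

Let $U$ be the unipotent radical of a Borel subgroup of
$\prod_i\mathrm{GL}_{r_i+1}$, acting on $Y$. It fixes exactly one point and one
line in each factor. Let $\NN_0\subseteq\NN$ be the locus where the flags are
these fixed ones and every $A_v$ is supported at the origin. Then $\NN_0$ is
closed and $U$-stable, and it contains $\NN^U$. By Borel's fixed point
theorem, it meets every connected component of $\NN$.

Let $\widetilde K\subseteq\prod_v\Gamma_v$ be the union of the products of
pieces indexed by the cells of $K$. By Lemmas~\ref{lemma:artin},
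\ref{lemma:length} and~\ref{lemma:chain}, the proper map
$\NN_0\to\prod_v\Gamma_v$ has image $\widetilde K$ and connected fibres. Now
$\widetilde K$ is a union of products of projective lines, one for each closed
cube of $K$, and two of them meet if and only if the cubes do. So the
components of $K$ correspond to those of $\NN_0$, which map onto those of
$\NN$.

To see that no two of them merge in $\NN$, attach to each point of $\NN$ the
non-empty box
\[
\prod_v\,[\ell(x_v),\,N_v+1-\ell(\bar x_v)].
\]
It lies in $K$, by Lemma~\ref{lemma:length}. By semicontinuity, it is contained
in the boxes of all nearby points. Hence the component of $K$ that contains
the box is locally constant on $\NN$. On $\NN_0$, the box is the closure of the
corresponding cell. This proves the assertion about components.

Let $\Bbbk=\CC$. By Lemma~\ref{lemma:unipotent}, the inclusions of $\NN^U$ in
$\NN_0$ and in $\NN$ are $1$-equivalences. So is $\NN_0\to\widetilde K$, by
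Lemma~\ref{lemma:artin} and Theorem~\ref{thm:smale}. Finally, decompose each
line of $\Gamma_v$ into its two marked points, an arc joining them, and a
$2$-cell. With the product cell structure, $\widetilde K$ contains $K$ as a
subcomplex with the same $1$-skeleton. Each additional $2$-cell is attached
along an edge followed by its reverse. Hence $K\to\widetilde K$ is a
$1$-equivalence.
\end{proof}

\subsection*{Diophantine equations}
From now on we use the same letter for a variable and for the corresponding
real coordinate. We may allow positive integer coefficients in a monotone
system. To multiply a term by $a$, multiply it by a new variable $\kappa$ of
range $a$, and add the inequality $\kappa\ge a$. This only adds a constant
coordinate to $K$.

\begin{lemma}
\label{lemma:equations}
For all $m,d\ge1$ there is a shape with the following property. Let $F$ and $G$
be polynomials of degree $d$ in $x_1,\dots,x_m$, in which every monomial of
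degree at most $d$ has a positive integer coefficient. Let $N_1,\dots,N_m$ be
positive integers. Then there is a monotone system of that shape, whose first
variables are the $x_i$ with ranges $N_i$, such that $K$ projects bijectively
to the set of integer solutions of $F=G$ in $\prod_i[1,N_i]$. Its ranges and
bounds are fixed polynomials in the $N_i$ and the coefficients of $F$ and $G$.
\end{lemma}

\begin{proof}
We first encode multiplication. Let $x$ and $y$ be distinct variables with
ranges $N$ and $N'$. Take new variables $w_1,\dots,w_4$ of range $NN'$, and
require that
\[
xy+\bar w_1,\quad x\bar y+\bar w_2,\quad \bar xy+\bar w_3,\quad
\bar x\bar y+\bar w_4\quad\text{are all at least }NN'+1,
\]
and that $w_1+w_2+w_3+w_4\ge(N+1)(N'+1)$. The five left-hand sides add up to
$(x+\bar x)(y+\bar y)+\sum_j(w_j+\bar w_j)$. This is at most the sum of the five
bounds, with equality only if all six coordinates are integers. So the
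inequalities hold if and only if $x$ and $y$ are integers and
$(w_1,\dots,w_4)=(xy,x\bar y,\bar xy,\bar x\bar y)$.

Next let $I$ and $J$ be disjoint sets of variables of the same size, with
positive coefficients $a_v$. Consider the inequalities
\[
\sum_Ia_vw_v+\sum_Ja_v\bar w_v\ge\sum_Ja_v(N_v+1),\qquad
\sum_Ia_v\bar w_v+\sum_Ja_vw_v\ge\sum_Ia_v(N_v+1).
\]
Adding them, we see in the same way that they hold if and only if the $w_v$
are integers and $\sum_Ia_vw_v=\sum_Ja_vw_v$. In both constructions, each bound
is at least the number of terms.

For each monomial of $F$, and separately for each monomial of $G$, start with a
new variable of range $1$ and multiply it successively by the required $x_i$.
Then impose $F=G$ as a linear equation in the results. All coordinates are
forced to be integers, and the new ones are determined by the $x_i$.
\end{proof}

\begin{thm}
\label{thm:diophantine}
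Let $F\in\mathbb Z[a_1,\dots,a_k,x_1,\dots,x_m]$. There is an integer $n_0$ such
that, for every product $X$ with at least $n_0$ factors, there is a polynomial
$P(a,N;t)\in\mathbb Q[a,N,t]$ with the following property. For all positive
integers $a_1,\dots,a_k,N$, the connected components of
$\Hilb^{P(a,N;\,\cdot\,)}(X)$ are in bijection with the solutions of $F(a,x)=0$
in $\{1,\dots,N\}^m$.
\end{thm}

\begin{proof}
Let $d\ge1$ bound the degree of $F$. Write $F=F_+-F_-$, where $F_+$ and $F_-$
have degree $d$ in $x$, and the coefficient in $F_\pm$ of each monomial in $x$
of degree at most $d$ is a non-zero element of $\mathbb N[a]$. Apply
Lemma~\ref{lemma:equations} to $F_+=F_-$, and then Theorem~\ref{thm:systems}.
\end{proof}

\begin{cor}
\label{cor:nomacaulay}
There is an integer $n_1$ such that the following hold for every product $X$
with at least $n_1$ factors. Let $\mathcal P_X$ be the set of Hilbert
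polynomials of subschemes of $X$.
\begin{enumerate}
\item There is $P(a;t)\in\mathbb Q[a,t]$ such that, for positive integers $a$,
$P(a;\cdot)\in\mathcal P_X$ if and only if $a$ is composite. Hence
$\mathcal P_X$ is not defined by any finite Boolean combination of polynomial
inequalities and congruences in the coefficients.
\item Membership in $\mathcal P_X$, with the coefficients given in binary, is
NP-hard.
\item No algorithm decides, given $P(N;t)\in\mathbb Q[N,t]$, whether
$P(N;\cdot)\in\mathcal P_X$ for some positive integer $N$.
\end{enumerate}
\end{cor}

\begin{proof}
We apply Theorem~\ref{thm:diophantine} three times. For (i), take
$F=(x_1+1)(x_2+1)-a$ and $N=a$. A Boolean combination as in the statement would
define an eventually periodic set of values of $a$, and the set of composite
numbers is not eventually periodic.

For (ii), deciding whether $a_1x^2+a_2y=a_3$ has a solution in non-negative
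integers is NP-complete \cite{MA78}. Take $F=a_1(x_1-1)^2+a_2(x_2-1)-a_3$ and
$N=a_3+1$.

For (iii), the theorem of Davis, Putnam, Robinson and Matiyasevich \cite{Mat93}
provides an $F(a,x)$ such that the set of positive integers $a$ for which
$F(a,x)=0$ is solvable in positive integers is not recursive. An integer $a$
lies in this set if and only if $P(a,N;\cdot)\in\mathcal P_X$ for some $N$.
\end{proof}

\subsection*{Fundamental groups}
To realize all groups in one ambient space, we must describe every
two-dimensional complex by a system of a single shape. The faces will be stored
in a bounded number of integers, by the device of G\"odel's $\beta$-function.

\begin{thm}
\label{thm:groups}
There is an integer $n_2$ such that, if $X$ is a product over $\CC$ with at
least $n_2$ factors, then every finitely presented group is the fundamental
group of a connected Hilbert scheme $\Hilb^P(X)$.
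\end{thm}

\begin{proof}
Realize the group as the fundamental group of a finite connected simplicial
complex $\Delta$ of dimension at most two. After barycentric subdivision, the
vertices can be coloured by $0,1,2$ so that no face repeats a colour. Label the
vertices by distinct powers of two, and let $N$ be the largest label. The
\emph{code} of a face is the sum of its labels. Let $M=(3N)!$. For non-empty
$S\subseteq\{0,1,2\}$, let $L_S$ be the product of the numbers $1+Mq$, where $q$
runs over the codes of the faces with colour set $S$.

The numbers $1+Mq$ with $1\le q\le3N$ are pairwise coprime and greater than
one. So, for integers $x_i\in[1,N]$, the equation
\begin{equation}
\label{eq:code}
\Big(1+M\sum_{i\in S}x_i\Big)u_S=L_S
\end{equation}
has an integer solution $u_S\in[1,L_S]$ if and only if $\sum_{i\in S}x_i$ is the
code of a face with colour set $S$. The solution is then unique. Add the sum of
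all monomials of degree at most two to both sides of \eqref{eq:code}, and let
$\Sigma_S$ be the system given by Lemma~\ref{lemma:equations}. The seven
systems $\Sigma_S$ are to share the variables $x_0,x_1,x_2$ and no others.

Introduce variables $z_0,z_1,z_2$ of range $2$, with the inequality
$\bar z_0+\bar z_1+\bar z_2\ge4$. It says that $z_i=1$ for some $i$. Replace each
inequality $f\ge b$ of $\Sigma_S$ by
\[
f+b\sum_{i\in S}z_i\ge b(|S|+1).
\]
This always holds if $z_i=2$ for some $i\in S$, and it is equivalent to $f\ge b$
otherwise. The shape of the resulting system is independent of $\Delta$. Let
$K$ be its solution complex.

At a point of $K$, let $S=\{i:z_i<2\}$, which is non-empty. The conditions on
the remaining coordinates are exactly the systems $\Sigma_{S'}$ with
$S'\subseteq S$. By the uniqueness of binary expansions, they say that the
$x_i$ with $i\in S$ are labels of vertices $v_i$ of colour $i$ that span a face,
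and they determine the auxiliary variables of these $\Sigma_{S'}$. Define
\[
\rho:K\longrightarrow|\Delta|,\qquad
\rho=\frac{\sum_{i\in S}(2-z_i)v_i}{\sum_{i\in S}(2-z_i)}.
\]
The map $\rho$ is continuous, since $v_i$ is locally constant where $z_i<2$. A
point of $|\Delta|$ determines the $z_i$, because $\max_i(2-z_i)=1$. It also
determines the $x_i$ with $i\in S$, and the auxiliary variables of the
$\Sigma_{S'}$ with $S'\subseteq S$. The other variables, apart from the constant
ones, are free. Thus every fibre of $\rho$ is a non-empty box, and $\rho$ is a
$1$-equivalence by Theorem~\ref{thm:smale}. Now apply
Theorem~\ref{thm:systems}.
\end{proof}

\begin{remark}
The theorem has a consequence for ideals in one fixed standard graded algebra,
which is the setting of \cite{CK13}. Let $R$ be the Segre ring of
$X=(\PP^1)^{n_2}$, and let $p(d)=P(d,\dots,d)$. Take $D$ large. Set $H(d)=0$ for
$d<D$ and $H(d)=\dim R_d-p(d)$ for $d\ge D$. By Gotzmann's regularity theorem,
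the $R$-ideals with Hilbert function $H$ are the truncations of the ideals of
subschemes with polynomial $p$. Their Hilbert scheme therefore has $\Hilb^P(X)$
as a connected component. So every finitely presented group is the fundamental
group of a connected component of a Hilbert scheme of $R$-ideals.
\end{remark}

\begin{remark}
The integers $n_1$ and $n_2$ can be computed from the proofs, but they are
large and we have not tried to minimize them. We do not know whether
Corollary~\ref{cor:nomacaulay} and Theorem~\ref{thm:groups} hold for two factors
of large dimension.
\end{remark}

\section{A Hartshorne type theorem for products}
\label{sec:classification}

\begin{thm}
\label{thm:classification}
Let $X$ be a product. Every non-empty $\Hilb^P(X)$ is connected if and only if
$X$ is a projective space, $(\PP^1)^2$ or $(\PP^1)^3$.
\end{thm}

We begin with the disconnected examples. That $\PP^2\times\PP^1$ has
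disconnected Hilbert schemes is due to Cid-Ruiz \cite{CR26}; we need the
statement for all larger pairs of factors.

\begin{lemma}
\label{lemma:twofactors}
If $a\ge2$ and $b\ge1$, then $\Hilb^{4s+2t-2}(\PP^a\times\PP^b)$ is
disconnected.
\end{lemma}

\begin{proof}
Let $W$ be the closed subset of those $Z$ that lie in a product of two lines.
Such a $Z$ contains a divisor of type $(2,4)$ on that surface. The divisor
already has polynomial $4s+2t-2$, so it equals $Z$. In particular $W$ is
non-empty. Since $\OO(-1,-4)$ and $\OO(-2,-3)$ have no $H^0$ or $H^1$ on
$\PP^1\times\PP^1$, we get $h^0(\OO_Z(1,0))=h^0(\OO_Z(0,1))=2$. For nearby
subschemes both numbers are at most $2$, so those subschemes also lie in a
product of two lines. Hence $W$ is open.

Finally, take a smooth plane quartic in $\PP^a\times\{q\}$, and attach lines in
the second factor at two of its points. This curve has polynomial $4s+2t-2$ and
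is not in $W$.
\end{proof}

\begin{lemma}
\label{lemma:fourfactors}
If $P=2(t_1+t_2+t_3+t_4)-1$, then $\Hilb^P((\PP^1)^4)$ is disconnected.
\end{lemma}

\begin{proof}
For a point $o$, let $E$ and $E'$ be the copies of $\PP^1\times\PP^1$ through $o$
in the directions $1,2$ and $3,4$. Let $W$ be the closed subset of those $Z$ that
lie in $E\cup E'$ for some $o$. Such a $Z$ contains divisors $C\subset E$ and
$C'\subset E'$ of type $(2,2)$. As $C\cap C'$ has length at most one, comparison
of Hilbert polynomials shows that $Z=C\cup C'$ and that $o\in C\cap C'$.
Conversely, every such union lies in $W$.

Let $e_1,\dots,e_4$ be the degrees of the coordinates, and let $Z\in W$. For
$i\in\{1,2\}$ and $j\in\{3,4\}$, we have $h^0(\OO_Z(e_i+e_j))=2+2-1=3$. If $u$ is a
sum of three distinct $e_i$, then a form of degree $u$ that vanishes on $Z$
vanishes on $E\cup E'$. So $h^0(\mathcal I_Z(u))=8-(4+2-1)=3$.

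For $Z'$ near $Z$, all these numbers are at most $3$. Hence the ideal of $Z'$
contains a non-zero form $f_{ij}$ of degree $e_i+e_j$ for each $i$ and $j$ as
above. In degree $e_1+e_2+e_3$, the four multiples of $f_{13}$ and $f_{23}$ by
coordinates are linearly dependent. Therefore $f_{13}$ and $f_{23}$ have a common
factor of degree $e_3$. The same argument applies to the other three pairs that
share an index. Thus, up to scalars, $f_{ij}=l_il_j$ for linear forms $l_i$ of
degree $e_i$. The ideal of $Z'$ contains $(l_1,l_2)(l_3,l_4)$, so $Z'\in W$, and
$W$ is open.

Take $Z\in W$ with $C$ smooth. Exchanging the second and third factors carries
$Z$ to a curve outside $W$.
\end{proof}

\begin{notation}
Let $x,y,z$ be affine coordinates on $(\PP^1)^3$. Let $\lambda$, $\mu$ and $\nu$
be finite order ideals in $\mathbb N^2$, regarded as sets of exponents of
monomials in $(y,z)$, $(x,z)$ and $(x,y)$. They define finite monomial schemes,
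and we write $C(\lambda,\mu,\nu)$ for the union of the cylinders over these
schemes in the directions $x$, $y$ and $z$. We call the cylinders the
\emph{legs}. For two such curves, we write $C\rightsquigarrow C'$ if $C\sim Z$ for
some $Z$ that contains $C'$ with finite colength. This relation is transitive,
by Lemma~\ref{lemma:points}.
\end{notation}

The next proof uses Hartshorne's distraction of a monomial scheme into a union
of linear spaces \cite{Har66}.

\begin{lemma}
\label{lemma:flatten}
Suppose that $\#\{i:(i,0)\in\mu\}\ge\#\{i:(i,0)\in\nu\}$. Then
$C(\lambda,\mu,\nu)\rightsquigarrow C(\lambda_0,\mu,\nu)$, where
$\lambda_0=\{(j,0):0\le j<|\lambda|\}$.
\end{lemma}

\begin{proof}
Choose distinct scalars $a_0=0,a_1,a_2,\dots$. Let $\Gamma$ be the reduced union
of the lines
\[
\{y=a_j,\,z=a_k\},\ (j,k)\in\lambda;\qquad
\{x=a_i,\,z=a_k\},\ (i,k)\in\mu;\qquad
\{x=a_i,\,y=a_j\},\ (i,j)\in\nu.
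\]
Evaluation on the grid of points $(a_i,a_j,a_k)$ shows that the Hilbert function
of $\Gamma$ in a large degree $t$ counts the $(i,j,k)\le t$ whose grid point lies
on $\Gamma$. These triples are the exponents of the standard monomials of
$C(\lambda,\mu,\nu)$, so the two curves have the same Hilbert polynomial.

Consider the operation of taking flat limits under scaling, first $z\to0$, then
$y\to0$, and then $x\to0$. It sends a finite set in the $(y,z)$-plane to the
monomial scheme whose column heights are the numbers of points on the lines
$y=\text{constant}$, in decreasing order. The same holds in the other two
planes. So the limit of $\Gamma$ contains $C(\lambda,\mu,\nu)$, and hence equals
it. Thus $\Gamma\sim C(\lambda,\mu,\nu)$.

Assume that $\lambda\ne\lambda_0$, so that the first column of $\lambda$ has height
at least two. Let $L_s$ be the line $\{y=s,\,z=0\}$, and let $\Gamma'$ be the union
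of the lines of $\Gamma$ other than $L_0$. Put $q=\#\{i:(i,0)\in\mu\}$. By the
hypothesis, $L_0$ meets $\Gamma'$ in exactly the $q$ reduced points $(a_i,0,0)$
with $i<q$. For general $s$, the line $L_s$ meets $\Gamma'$ in the $q$ reduced
points $(a_i,s,0)$. Hence $\Gamma'\cup L_s$ has the same Hilbert polynomial as
$\Gamma$, and its flat limit at $s=0$ is $\Gamma$.

Apply the scaling operation to $\Gamma'\cup L_s$. The limit contains
$C(\lambda',\mu,\nu)$, where $\lambda'$ is obtained from $\lambda$ by shortening the
first column by one, adding a column of height one, and sorting. The colength
is finite, since the multidegrees agree. So
$C(\lambda,\mu,\nu)\rightsquigarrow C(\lambda',\mu,\nu)$. As $\lambda'$ has more
columns than $\lambda$, repeating this step leads to $\lambda_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:classification}]
A product that is not listed has either two factors as in
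Lemma~\ref{lemma:twofactors} or four factors $\PP^1$. By
Lemmas~\ref{lemma:cylinder}, \ref{lemma:twofactors} and~\ref{lemma:fourfactors}, it
has a disconnected Hilbert scheme. Projective spaces are covered by
\cite{Har66}. By Lemma~\ref{lemma:cylinder}, it remains to treat $X=(\PP^1)^3$.

Every connected component of $\Hilb^P(X)$ contains a point fixed by the Borel
subgroup that fixes the origin. Such a subscheme $Z$ is torus-invariant, and the
closures of its associated points pass through the origin. So it is defined by
monomials in $x,y,z$. We must connect any two of these, and may assume that
$Z\ne X$. Write the ideal as $uI'$, where $u$ is a monomial and $I'$ defines a
scheme of dimension at most one. The quadratic part of $P$ determines $u$, and
then $P$ determines the Hilbert polynomial of that scheme. Multiplication by $u$
is a morphism of Hilbert schemes, so we may assume that $\dim Z\le1$.

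Now $Z$ contains some $C(\lambda,\mu,\nu)$ with finite colength. Number the
directions so that the degrees of the legs, which are determined by $P$, satisfy
$d_1\ge d_2\ge d_3\ge0$. Let $q_{ij}$ be the degree of the part of leg $i$ that
lies in the coordinate plane spanned by the directions $i$ and $j$.
Lemma~\ref{lemma:flatten} says, by symmetry, that if $\{i,j,k\}=\{1,2,3\}$ and
$q_{ji}\ge q_{ki}$, then leg $i$ can be flattened into the plane $ij$ without
changing the other legs. Afterwards $q_{ij}=d_i$ and $q_{ik}=\min(d_i,1)$.

Leg $1$ can be flattened into one of the planes $12$ and $13$. If it is $12$, we
can flatten leg $2$ into the plane $12$, since $d_1\ge q_{32}$. Then we can flatten
leg $3$ into the plane $13$, since $\min(d_1,1)\ge\min(d_2,1)$. If instead it is
$13$, we can flatten leg $3$ into the plane $13$, since $d_1\ge q_{23}$. Then leg $2$
goes into the plane $12$, since $\min(d_1,1)\ge\min(d_3,1)$, and finally leg $1$ goes
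into the plane $12$, since $d_2\ge d_3$.

In both cases we reach the same curve $C_0$, which depends only on the $d_i$. By
Lemma~\ref{lemma:points}, $Z$ is connected to a subscheme that contains $C_0$ with
finite colength. This colength is determined by $P$, so the same lemma connects
any two such subschemes.
\end{proof}

\section{Unipotent actions}
\label{sec:unipotent}

Nothing in this section relies on the earlier ones. We work over $\CC$, and
varieties may be reducible. Recall that a projective variety can be triangulated
compatibly with finitely many closed subvarieties. We need the following case of
S.~Smale's Vietoris theorem.

\begin{thm}[\cite{Sma57}]
\label{thm:smale}
A continuous surjection between compact polyhedra, whose fibres are homeomorphic
to connected and simply connected polyhedra, is a $1$-equivalence.
\end{thm}

G.~Horrocks \cite{Hor69} proved the next lemma for algebraic fundamental groups;
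see \cite{Fuj95} for the analytic setting. We include a proof of the form that
we use.

\begin{lemma}
\label{lemma:unipotent}
If a unipotent group $U$ acts on a projective variety $W$, then $W^U\to W$ is a
$1$-equivalence.
\end{lemma}

\begin{proof}
Using a normal series, we may assume that $U=\mathbb G_a$. Suppose that
$W\ne W^U$. By Rosenlicht's theorem on generic quotients, $W$ has a non-empty
invariant open subset that is equivariantly isomorphic to $\mathbb A^1\times S$,
with $S$ smooth and irreducible. Its complement $W'$ contains $W^U$. By
Noetherian induction, it suffices to show that $W'\to W$ is a $1$-equivalence.

Let $\bar S$ be a smooth projective compactification of $S$, and let $D$ be the
complement of $\mathbb A^1\times S$ in $\PP^1\times\bar S$. Both
$\PP^1\times\bar S$ and $D$ map onto $\bar S$ with points or projective lines as
fibres. So $D\to\PP^1\times\bar S$ is a $1$-equivalence, by
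Theorem~\ref{thm:smale}.

Resolve the rational map $\PP^1\times\bar S\dashrightarrow W$ by blowing up smooth
centres that lie over $D$. We get a morphism $f:\widetilde W\to W$; let
$\widetilde D$ be the preimage of $D$ in $\widetilde W$. The fibres of each blow-up
are projective spaces. By Theorem~\ref{thm:smale} again,
$\widetilde D\to\widetilde W$ is a $1$-equivalence of connected spaces.

Since $f$ maps the dense open set $\widetilde W\minus\widetilde D$ isomorphically
onto $W\minus W'$, we have $f(\widetilde D)\subseteq W'$. By compactness, $W$ is the
space obtained by attaching $\widetilde W$ to $W'$ along $\widetilde D$. Van Kampen's
theorem completes the proof.
\end{proof}

\end{document}
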